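\documentclass{amsart}
\usepackage{amsthm,amssymb,mathtools,enumerate,fullpage}
\usepackage{hyperref}

\numberwithin{section}{part}
\renewcommand{\thepart}{\Alph{part}}
\renewcommand{\thesection}{\thepart\arabic{section}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Tb}{\overline{T}}
\newcommand{\eps}{\varepsilon}
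\newcommand{\ur}{\mathrm{ur}}
\newcommand{\str}{\mathrm{str}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\Hf}{H^1_{\mathrm{f}}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\tr}{tr}

\title{Non-vanishing of quadratic twists in arbitrarily large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that many quadratic twists of a symplectic automorphic $L$-function over $\QQ$ are non-zero at the centre, under hypotheses on its weight and on its Galois representation modulo $2$, but with no bound on its degree. We verify these hypotheses for symmetric powers of suitable non-CM newforms, which gives examples in every even degree. In degrees divisible by $4$, we also obtain families of fixed level in which the first non-vanishing twist is bounded independently of the weight.
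\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Overview}
Let $\pi$ be a self-dual cuspidal automorphic representation of $\GL_{2m}$ over $\QQ$, and let $\chi_d$ be the character of $\QQ(\sqrt d)$. One expects that $L(\pi\otimes\chi_d,\tfrac12)\ne0$ for infinitely many square-free $d$, unless root numbers prevent it. For $m=1$ this goes back to Waldspurger \cite{Wal}. The usual approach is to evaluate an average over $d$, and this reaches its limit in degree $4$, since the conductor of the twist grows like $|d|^{2m}$. We know of no earlier case in which the expectation has been confirmed for a non-induced cuspidal $\pi$ of degree greater than $4$.

In this paper we confirm it for a class of representations of unbounded degree. Write
\[
 N^{\pm}(\pi,X)=\#\left\{d \text{ square-free}:\ d\equiv1\bmod 8,\ \ 0<\pm d\le X,\ \ L(\pi\otimes\chi_d,\tfrac12)\ne0\right\}.
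\]
Our general result is Theorem \ref{thm:general}. It has the following consequences, in which $f$ is a newform of even weight $k\ge4$, odd level and trivial character.
\begin{enumerate}[(i)]
\item Let $n\equiv3\bmod4$. Suppose that the mod $2$ representation of $f$ has image $\SL_2(\FF_q)$ with $q>n$. Suppose also that, for each positive $j\le n$ with $j\equiv n\bmod 8$, there is a prime at which $f$ is supercuspidal and inertia has cyclic image of order $j$. (For $n=3$ or $7$ this is a condition at a single prime.) Then
\[
 N^{\pm}(\Sym^nf,X)\gg X/(\log X)^{\beta},\qquad\text{where } \beta<1 \text{ and } \beta\le n^2/q.
\]
This is proved in Section \ref{sect:large}.
\item At a suitable fixed level, the hypotheses of (i) hold for $\gg k$ newforms of each large weight $k$, and a single finite set of discriminants contains a non-vanishing twist for every one of them. See Section \ref{sect:weight}.
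\item For every odd $n$, there are infinitely many non-CM newforms $f$ with $N^{\pm}(\Sym^nf,X)\gg X/(\log X)^{\beta}$ for some $\beta<1$. These are constructed in Section \ref{sect:CM}.
\end{enumerate}

The proofs use no averages of $L$-values. Skinner and Urban \cite{SU} have shown, by deforming a critical-slope Eisenstein series in a $p$-adic family, that a central zero gives rise to a non-zero Selmer class over an imaginary quadratic field. We take $p=2$, because all the quadratic twists of a Galois representation are congruent modulo $2$. It is then enough to find twists of both signs whose $2$-adic Selmer groups vanish, and we do this by descent.

The descent has to overcome three difficulties. We do not know the local condition at $2$ explicitly; we cannot appeal to the $2$-parity conjecture; and symmetric powers are usually reducible modulo $2$. Accordingly, we use nothing about the local condition at $2$ except that it is isotropic, and we treat the irreducible constituents one at a time. For each constituent we use a \emph{switching prime}, at which its local cohomology is a plane containing two different lines that can be selected by twisting. This takes the place of a parity theorem.

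We do not solve the problem for an arbitrary $\pi$, and we do not obtain a positive proportion of twists. The statements about $L$-values rely on the theorem of Skinner and Urban and on the other results recalled in Part B. The statements about Selmer groups are independent of that theorem.

\subsection*{Relation to other work}
For analytic results on quadratic twists, see \cite{BFH90,FH} in degree $2$, \cite{BFH04} in degree $3$, and \cite{Li} for the second moment in degree $2$, which is a problem of degree $4$. Ono \cite{Ono} obtained lower bounds of the shape $X/(\log X)^\beta$ in degree $2$ from congruences modulo $2$. More is known if characters of arbitrary order are allowed: Radziwi{\l}{\l} and Yang \cite{RY} treat $\GL_4$, and Dimitrov, Januszewski and Raghuram \cite{DJR} treat ordinary symplectic representations of $\GL_{2m}$ using $p$-adic $L$-functions. These results do not produce quadratic characters. Hoffstein, Jung and Lee \cite{HJL} prove non-vanishing for symmetric cubes as the form varies, and Mundy \cite{Mun} studies symmetric cube Selmer groups when the sign is $-1$.

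The idea of lowering a $2$-Selmer rank by twisting at a prime chosen with the Chebotarev theorem is taken from Mazur and Rubin \cite{MR10}. The use of collections of local characters in place of global ones follows \cite{KMR}. For abelian varieties these methods have been developed much further, for instance in \cite{Mor,Smi,BFM}. For elliptic curves, such results give information about $L$-values through $2$-converse theorems like that of Burungale and Tian \cite{BT}; our strategy is a higher-rank version of this combination. The use of supercuspidal primes to force a large residual image comes from Khare and Wintenberger \cite{KW}.

\part{Selmer groups of quadratic twists}

\section{Notations}\label{sect:notations}

Let $E/\QQ_2$ be a finite extension, with integers $\cO$, uniformizer $\varpi$ and residue field $\FF$. We write $\eps$ for the $2$-adic cyclotomic character, and $I_\ell$, $\Frob_\ell$ for an inertia group and an arithmetic Frobenius at $\ell$. For a finite set of places $S$, let $G_S$ be the Galois group of the maximal extension of $\QQ$ unramified outside $S$.

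In Part A, $T$ is a non-zero finite free $\cO$-module with a continuous action of $G_S$, where $2,\infty\in S$, and with a perfect alternating Galois-equivariant pairing $T\times T\to\cO(1)$. We assume that $V=T\otimes E$ is de Rham at $2$, and we put $\Tb=T/\varpi T$. Let $F$ be the number field cut out by $T/2T$, and let $\Gamma=\Gal(F/\QQ)$. Since $E$ may be ramified, $\Gamma$ need not act faithfully on $\Tb$.

If $\ell$ is odd and $M$ is a self-dual representation of $G_{\QQ_\ell}$ over $\FF$, then local duality and the Euler characteristic formula give
\begin{equation}\label{eq:euler}
 \dim H^1(\QQ_\ell,M)=2\dim H^0(\QQ_\ell,M).
\end{equation}

\begin{definition}
Let $\ell$ be an odd prime.
\begin{itemize}
\item We say $\ell$ is \emph{neutral} if $H^0(\QQ_\ell,\Tb)=0$, so that $H^1(\QQ_\ell,\Tb)=0$.
\item We say $\ell$ is a \emph{switching prime} if $I_\ell$ acts on $T$ through a cyclic group of odd order (possibly trivial), and $\Frob_\ell$ acts on $T^{I_\ell}/2T^{I_\ell}$ as an involution which makes it a free $(\cO/2)[\ZZ/2]$-module.
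\end{itemize}
\end{definition}

\begin{definition}\label{def:adm}
We say $T$ is \emph{admissible} if there is an orthogonal decomposition $\Tb=M_1\oplus\dots\oplus M_s$ into absolutely irreducible representations, and the following conditions hold.
\begin{enumerate}[(a)]
\item We have $H^1(\Gamma,M_i)=0$ for all $i$.
\item For each $i$ there is a switching prime $\lambda_i$ such that $\dim M_i^{I_{\lambda_i}}=2$ and $M_h^{I_{\lambda_i}}=0$ for all $h<i$.
\item There is no quadratic field in which every neutral prime splits.
\end{enumerate}
\end{definition}

We assume for the rest of Part A that $T$ is admissible, and that $S$ contains the $\lambda_i$. Let $\beta(T)$ be the proportion of elements of $\Gamma$ which fix a non-zero vector of $\Tb$. The neutral primes have density $1-\beta(T)$. Condition (c) implies that there are infinitely many of them, so $\beta(T)<1$.

Our aim is the following result on Bloch--Kato Selmer groups.

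\begin{theorem}\label{thm:selmer}
For each sign $\pm$ and all large $X$, the number of square-free $d\equiv1\bmod 8$ with $0<\pm d\le X$ and
\[
 \Hf(\QQ,V\otimes\chi_d)=0
\]
is $\gg X/(\log X)^{\beta(T)}$. The least $|d|$ among these integers is bounded in terms of $F$, $S$ and $\dim V$ alone.
\end{theorem}

\section{Local conditions}

Let $v$ be a place and $\eta$ a character of $G_{\QQ_v}$ with $\eta^2=1$. Let $\Hf(\QQ_v,T\otimes\eta)$ be the preimage of $\Hf(\QQ_v,V\otimes\eta)$ in $H^1(\QQ_v,T\otimes\eta)$; for $v=\infty$ this is the whole group. The reduction of $T\otimes\eta$ is $\Tb$, with a pairing independent of $\eta$. We define
\[
 \cL_v(\eta)=\operatorname{image}\left(\Hf(\QQ_v,T\otimes\eta)\to H^1(\QQ_v,\Tb)\right).
\]
If $v$ is an odd prime at which $T\otimes\eta$ is unramified, then $H^1(I_v,T\otimes\eta)$ is torsion-free, so $\cL_v(\eta)$ consists of unramified classes.

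\begin{lemma}\label{lem:isotropic}
The local Tate pairing is identically zero on $\cL_v(\eta)$.
\end{lemma}

\begin{proof}
For finite $v$, the space $\Hf(\QQ_v,V\otimes\eta)$ is its own annihilator \cite[Proposition 3.8]{BK}, and $H^2(\QQ_v,\cO(1))=\cO$ is torsion-free. For $v=\infty$ we have $H^2(\RR,\cO(1))=0$. In both cases the pairing vanishes before reduction modulo $\varpi$.
\end{proof}

\begin{lemma}\label{lem:transverse}
Let $\ell$ be an odd prime, and $U$ a finite free $\cO$-module with an unramified action of $G_{\QQ_\ell}$. Suppose that $D=(U/2U)^{\Frob_\ell}$ is a direct summand of $U/2U$ as an $\cO$-module. If $\eta$ is a ramified quadratic character, then the image of $H^1(\QQ_\ell,U\otimes\eta)$ in $H^1(\QQ_\ell,U/\varpi U)$ contains no non-zero unramified class.
\end{lemma}

\begin{proof}
Let $\sigma$ generate the maximal pro-$2$ quotient of $I_\ell$. It acts on $U\otimes\eta$ as $-1$. So $H^0(I_\ell,U\otimes\eta)=0$, and evaluation at $\sigma$ identifies $H^1(I_\ell,U\otimes\eta)$ with $U/2U$. This identification commutes with Frobenius, because a cocycle takes the same value at all odd powers of $\sigma$, and $\eta\equiv1\bmod2$. By inflation--restriction we obtain $H^1(\QQ_\ell,U\otimes\eta)\cong D$.

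The map from this group to $H^1(I_\ell,U/\varpi U)\cong U/\varpi U$ is reduction modulo $\varpi$. As $D$ is a direct summand, its kernel is $\varpi D$. These classes have zero image in $H^1(\QQ_\ell,U/\varpi U)$.
\end{proof}

\begin{corollary}\label{cor:local}
Let $\eta$ be a ramified quadratic character of $G_{\QQ_\ell}$.
\begin{enumerate}[(i)]
\item If $\ell\notin S$ and $\Frob_\ell$ has odd order in $\Gamma$, then $\cL_\ell(\eta)\cap H^1_{\ur}(\QQ_\ell,\Tb)=0$.
\item If $\ell$ is a switching prime, then $\cL_\ell(\eta)\cap\cL_\ell(1)=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (i), averaging over the powers of $\Frob_\ell$ shows that the lemma applies to $U=T$.

In case (ii), averaging over inertia gives an orthogonal decomposition $T=U\oplus U'$, where $U=T^{I_\ell}$ and $U'/\varpi U'$ has no inertial invariants. By \eqref{eq:euler} we have $H^1(\QQ_\ell,U'/\varpi U')=0$, so both local conditions come from $U$. In particular, $\cL_\ell(1)$ consists of unramified classes. The invariants of a free $(\cO/2)[\ZZ/2]$-module form an $\cO$-module direct summand, so the lemma applies to $U$.
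\end{proof}

\section{Global classes}

\subsection{Twisting data}

\begin{definition}
A \emph{twisting datum} is a collection $\underline\eta=(\eta_v)_{v\in\Sigma}$ of local characters with $\eta_v^2=1$. Here $\Sigma$ is a finite set of places which contains no neutral prime, and contains every place of $S$ which is not a neutral prime. Its Selmer group is
\[
 \Sel(\underline\eta)=\left\{c\in H^1(\QQ,\Tb):\ \loc_vc\in\cL_v(\eta_v)\text{ for }v\in\Sigma,\ \ \loc_vc\text{ unramified for }v\notin\Sigma\right\}.
\]
\end{definition}

Thus $\Sigma$ contains $2$, $\infty$ and the $\lambda_i$. We say a global character $\chi$ with $\chi^2=1$ \emph{realises} $\underline\eta$ if it restricts to $\eta_v$ for each $v\in\Sigma$, and every prime outside $\Sigma$ at which it ramifies is neutral.

\begin{lemma}\label{lem:control}
If $\chi$ realises $\underline\eta$ and $\Sel(\underline\eta)=0$, then $\Hf(\QQ,V\otimes\chi)=0$.
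\end{lemma}

\begin{proof}
Let $S'$ be a finite set containing $S$, $\Sigma$ and the primes at which $\chi$ ramifies. Let $H$ be the preimage of $\Hf(\QQ,V\otimes\chi)$ in the finitely generated $\cO$-module $H^1(G_{S'},T\otimes\chi)$. This submodule is saturated, so $H/\varpi H$ injects into $H^1(G_{S'},\Tb)$.

The image satisfies the conditions at $\Sigma$ by definition. A prime outside $\Sigma$ is either neutral or unramified for $T\otimes\chi$, so the image satisfies the other conditions too. Hence $H/\varpi H=0$, and so $H=0$.
\end{proof}

\begin{lemma}\label{lem:realise}
Let $\underline\eta$ be a twisting datum. For large $X$, the number of square-free $d$ with $|d|\le X$ such that $\chi_d$ realises $\underline\eta$ is $\gg X/(\log X)^{\beta(T)}$.
\end{lemma}

\begin{proof}
By condition (c), there is a finite set $P$ of neutral primes such that no quadratic field unramified outside $\Sigma$ is split at every prime of $P$. Consider the map
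\[
 H^1(G_{\Sigma\cup P},\ZZ/2)\to\bigoplus_{v\in\Sigma}H^1(\QQ_v,\ZZ/2).
\]
By Poitou--Tate duality, an element of the annihilator of its image comes from a class in the source which is trivial at every prime of $P$. Such a class is zero, so the map is surjective. Thus some $\chi_{d_0}$ realises $\underline\eta$.

Let $\mathcal E$ be the set of square-free products of neutral primes which lie outside $S$ and do not divide $d_0$. If $e\in\mathcal E$ has trivial image in the finite group $A=\prod_{v\in\Sigma}\QQ_v^\times/\QQ_v^{\times2}$, then $\chi_{d_0e}$ also realises $\underline\eta$. For each $a\in A$ in the image of $\mathcal E$, fix a preimage $e_a$. By the Chebotarev theorem and Wirsing's theorem \cite{Wir}, there are $\gg X/(\log X)^{\beta(T)}$ elements $e\le X$ of $\mathcal E$ which are coprime to all the $e_a$. If such an $e$ has image $a$, then $ee_a\in\mathcal E$ has trivial image. The map $e\mapsto ee_a$ has bounded fibres and increases size by a bounded factor, so the result follows.
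\end{proof}

\subsection{Auxiliary primes}

\begin{lemma}\label{lem:cheb}
Let $S'\supseteq S$ be finite. There is a finite set $\cP$ of primes outside $S'$, depending only on $F$ and $S'$, with the following property.

Let $M$ be an absolutely irreducible $\FF[\Gamma]$-module with $H^1(\Gamma,M)=0$, and let $\tau\in\Gamma$ satisfy $\dim M^\tau=2$. If $c,c'\in H^1(G_{S'},M)$ are linearly independent, then there is $\ell\in\cP$ such that $\Frob_\ell$ is conjugate to $\tau$, and $\loc_\ell c$, $\loc_\ell c'$ form a basis of $H^1_{\ur}(\QQ_\ell,M)$.
\end{lemma}

\begin{proof}
The image $B$ of $\FF_2[\Gamma]$ in $\End_{\FF}(M)$ spans this algebra over $\FF$. So $B$ is a finite prime ring, and hence a matrix algebra over a subfield $\FF_0$ of $\FF$. Thus $M=M_0\otimes_{\FF_0}\FF$, where $M_0$ is a simple $\FF_2[\Gamma]$-module and $B=\End_{\FF_0}(M_0)$. Put $H=H^1(G_{S'},M_0)$. This is a finite-dimensional $\FF_0$-vector space, and $H^1(G_{S'},M)=H\otimes_{\FF_0}\FF$.

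Let $G'$ be the kernel of $G_{S'}\to\Gamma$. Evaluation of cocycles defines an equivariant homomorphism
\[
 G'\to\Hom_{\FF_0}(H,M_0).
\]
Its image is a $B$-submodule, so it equals $\Hom_{\FF_0}(H/H',M_0)$ for some subspace $H'$. The classes in $H'$ restrict to zero on $G'$, so they come from $H^1(\Gamma,M_0)=0$. The homomorphism is therefore surjective.

Fix a lift $\tilde\tau\in G_{S'}$ of $\tau$. For $g\in G'$ and a cocycle $b$, we have $b(g\tilde\tau)=b(g)+b(\tilde\tau)$. So every linear map
\[
 H\to M_0/(\tau-1)M_0\cong\FF_0^2
\]
is given by evaluation at some element above $\tau$. By the Chebotarev theorem we may take this element to be a Frobenius at a prime $\ell\notin S'$. The map is then the localisation $H\to H^1_{\ur}(\QQ_\ell,M_0)$.

Choose one such prime for each $M_0$, each $\tau$ and each linear map, and let $\cP$ be the resulting finite set. Given $c$ and $c'$, some $2\times2$ minor of their coordinates in an $\FF_0$-basis of $H$ is non-zero. The prime attached to the corresponding coordinate projection has the required property.
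\end{proof}

\section{Selmer vanishing}

\begin{proposition}\label{prop:descent}
For either choice of $\eta_\infty$, there is a twisting datum $\underline\eta$ with this component at $\infty$ such that $\eta_2=1$ and $\Sel(\underline\eta)=0$. It can be taken from a finite set which depends only on $F$, $S$ and $\dim V$.
\end{proposition}

\begin{proof}
Put $Y_i=M_1\oplus\dots\oplus M_i$ and $\Sel_i(\underline\eta)=\Sel(\underline\eta)\cap H^1(\QQ,Y_i)$. Each $Y_i$ is self-dual. We begin with any datum supported in $S$ which has the required components at $2$ and $\infty$; these two components will never be changed. Suppose that $\Sel_{i-1}(\underline\eta)=0$, as is the case for $i=1$. We shall modify $\underline\eta$ so that $\Sel_i(\underline\eta)=0$.

Write $\lambda=\lambda_i$, and let $\tau\in\Gamma$ generate the image of $I_\lambda$. By condition (b), $\tau$ has odd order, $\dim M_i^\tau=2$ and $Y_{i-1}^\tau=0$. By \eqref{eq:euler}, the group $H^1(\QQ_v,Y_{i-1})$ vanishes if $v=\lambda$, or if $v\notin S$ and $\Frob_v$ is conjugate to $\tau$. We only alter the datum at such places, so $\Sel_{i-1}$ remains zero.

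The space $M_i^{I_\lambda}$ is a two-dimensional direct summand of the free $\FF[\ZZ/2]$-module $\Tb^{I_\lambda}$, so it is free of rank one. Hence
\[
 H^1(\QQ_\lambda,Y_i)=H^1(\QQ_\lambda,M_i)\quad\text{has dimension }2.
\]

For $v\ne\lambda$, let $\cF_v\subseteq H^1(\QQ_v,Y_i)$ be the local condition defining $\Sel_i(\underline\eta)$, and let $\cF_v^\perp$ be its annihilator in $H^1(\QQ_v,Y_i)$. We have $\cF_v\subseteq\cF_v^\perp$ by Lemma \ref{lem:isotropic}, with equality for $v\notin\Sigma$. Define subspaces $\cS^{\str}\subseteq\cS^{\rel}\subseteq\cD$ of $H^1(\QQ,Y_i)$ by
\begin{align*}
 \cD&=\{c:\ \loc_vc\in\cF_v^\perp\text{ for all }v\ne\lambda\},\\
 \cS^{\rel}&=\{c:\ \loc_vc\in\cF_v\text{ for all }v\ne\lambda\},\\
 \cS^{\str}&=\{c\in\cS^{\rel}:\ \loc_\lambda c=0\}.
\end{align*}
By Poitou--Tate duality \cite[Theorem 2.3.4]{MR04}, the spaces $\loc_\lambda\cS^{\rel}$ and $\loc_\lambda\cD$ are exact annihilators of each other in $H^1(\QQ_\lambda,Y_i)$. The first is contained in the second, so
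\begin{equation}\label{eq:PT}
 \dim\loc_\lambda\cS^{\rel}\le1\le\dim\loc_\lambda\cD.
\end{equation}

\emph{Step 1: we may arrange that $\cS^{\str}=0$.} Suppose $0\ne c\in\cS^{\str}$. Since $\Sel_{i-1}(\underline\eta)=0$, the $M_i$-component of $c$ is non-zero, although it vanishes at $\lambda$. By \eqref{eq:PT}, there is $c'\in\cD$ whose $M_i$-component does not vanish at $\lambda$. These two components are therefore linearly independent. Apply Lemma \ref{lem:cheb} to them, with $S'=S\cup\Sigma$. We obtain a prime $\ell$, with Frobenius conjugate to $\tau$, such that $\loc_\ell c$ and $\loc_\ell c'$ form a basis of
\[
 H^1_{\ur}(\QQ_\ell,M_i)=H^1_{\ur}(\QQ_\ell,Y_i).
\]
This prime is not neutral. Add it to $\Sigma$, and take $\eta_\ell$ to be ramified.

Let $b$ lie in the group $\cS^{\str}$ of the new datum. Its local pairings with $c$ and $c'$ vanish at $\lambda$, since $\loc_\lambda b=0$. They vanish at each $v\ne\lambda,\ell$, since $c,c'\in\cD$. By global reciprocity they vanish at $\ell$ as well. So $\loc_\ell b$ annihilates $H^1_{\ur}(\QQ_\ell,Y_i)$, and is therefore unramified. Corollary \ref{cor:local}(i) now gives $\loc_\ell b=0$.

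Thus the new group $\cS^{\str}$ is contained in the old one, and it does not contain $c$. After finitely many repetitions we have $\cS^{\str}=0$.

\emph{Step 2: the choice of $\eta_\lambda$.} The group $\cS^{\rel}$ does not depend on $\eta_\lambda$. It now injects into $H^1(\QQ_\lambda,Y_i)$, and by \eqref{eq:PT} its image has dimension at most one. By Corollary \ref{cor:local}(ii), there are two choices of $\eta_\lambda$ whose local conditions intersect in zero. A line cannot lie in both of them. For at least one of these choices we therefore have $\Sel_i(\underline\eta)=0$, which completes the induction.

Finally, at stage $i$ the number of repetitions of Step 1 is at most $\dim H^1(G_{S\cup\Sigma},Y_i)$, where $\Sigma$ is the set reached at the start of that stage. This is bounded in terms of $F$, $S\cup\Sigma$ and $\dim V$. Each new prime is taken from a finite set which depends only on $F$ and on the places already used. This proves the last assertion.
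\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:selmer}]
Take a datum as in Proposition \ref{prop:descent}. If $d$ is square-free and $\chi_d$ realises it, then $d\equiv1\bmod8$, and the sign of $d$ is determined by $\eta_\infty$. Lemmas \ref{lem:control} and \ref{lem:realise} give the lower bound.

The set of neutral primes depends only on which simple $\FF_2[\Gamma]$-modules occur in $\Tb$. So, given $F$, $S$ and $\dim V$, there are finitely many possibilities for this set and for the datum. Choosing one realising character in each case gives the bound on $|d|$.
\end{proof}

\part{Central values and Selmer groups: background}

\section{The theorem of Skinner and Urban}

We normalise Hodge--Tate weights so that $\eps$ has weight $-1$.

\begin{assumption}\label{ass:pi}
The representation $\pi$ is a regular algebraic, cuspidal automorphic representation of $\GL_{2m}$ over $\QQ$, which is self-dual of symplectic type and unramified at $2$. Let $V_\pi$ be a $2$-adic Galois representation attached to it, normalised so that $L(V_\pi,s)=L(\pi,s+\tfrac12)$. We assume that $V_\pi$ remains absolutely irreducible over every imaginary quadratic field, and that neither $0$ nor $-1$ is a Hodge--Tate weight of $V_\pi$.
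\end{assumption}

\begin{theorem}[Skinner--Urban {\cite[Theorem 4.3.1]{SU}}]\label{thm:SU}
Let $\pi$ satisfy Assumption \ref{ass:pi}, and let $K$ be an imaginary quadratic field in which $2$ splits. If the base change $\pi_K$ satisfies $L(\pi_K,\tfrac12)=0$, then $\Hf(K,V_\pi)\ne0$.
\end{theorem}

\begin{remark}
The theorem is formulated in \emph{op.cit.} for a cuspidal representation of a unitary group, whose component at infinity is a holomorphic discrete series, and for a prime $p$ split in $K$. In our case $\pi_K$ is cuspidal, since $\pi$ is not isomorphic to its twist by the character of $K$, and it is conjugate-symplectic. So it descends to the quasi-split group $\mathrm U(m,m)$ by \cite[Theorem 2.5.2]{Mok}. The parameter is stable, so we may choose the holomorphic member of the packet at infinity.

The existence of Galois representations for holomorphic eigenforms on unitary groups, with the expected local properties, was a hypothesis in \cite{SU}. For the groups $\mathrm U(m,m)$ and $\mathrm U(m+1,m+1)$ which occur here, it follows from \cite{Mok} together with \cite{Shi,CH,Car12,Car14}. Our use of Theorem \ref{thm:SU} thus relies on Mok's endoscopic classification, and so on the stabilisation of the twisted trace formula.
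\end{remark}

Combining this with Part A gives our general non-vanishing theorem.

\begin{theorem}\label{thm:general}
Let $\pi$ satisfy Assumption \ref{ass:pi}, and suppose that $V_\pi$ contains an admissible lattice $T$. Then, for each sign and all large $X$,
\[
 N^\pm(\pi,X)\gg X/(\log X)^{\beta(T)}.
\]
The least $|d|$ which is counted is bounded in terms of $F$, $S$ and $m$.
\end{theorem}

\begin{proof}
Let $d$ be one of the integers counted in Theorem \ref{thm:selmer}. That theorem also provides an integer $d'$ of the opposite sign with the same properties. The field $K=\QQ(\sqrt{dd'})$ is imaginary, $2$ splits in it, and
\[
 \Hf(K,V_\pi\otimes\chi_d)=\Hf(\QQ,V_\pi\otimes\chi_d)\oplus\Hf(\QQ,V_\pi\otimes\chi_{d'})=0.
\]
The twist $\pi\otimes\chi_d$ satisfies Assumption \ref{ass:pi}. So Theorem \ref{thm:SU} gives $L(\pi\otimes\chi_d,\tfrac12)\,L(\pi\otimes\chi_{d'},\tfrac12)\ne0$.
\end{proof}

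\section{Symmetric powers}\label{sect:sym}

Fix an embedding $\overline\QQ\hookrightarrow\overline\QQ_2$. Let $f$ be a newform of even weight $k$, odd level and trivial character. We write $\rho_f:G_\QQ\to\GL_2(\cO)$ for its Galois representation, normalised by
\[
 \det\rho_f=\eps,\qquad \tr\rho_f(\Frob_\ell)=\ell^{1-k/2}a_\ell(f),
\]
and $\bar\rho_f$ for its reduction modulo $\varpi$. We enlarge $E$ whenever convenient.

Suppose that $f$ is not CM, that $k\ge4$, and that $n$ is odd. By Newton and Thorne \cite{NT}, every symmetric power of $f$ is a cuspidal automorphic representation. We write $\pi=\Sym^nf$ for the $n$-th one, in the unitary normalisation, so that
\[
 V_\pi=\Sym^n\rho_f\otimes\eps^{(1-n)/2}.
\]
Then $\pi$ satisfies Assumption \ref{ass:pi}. Indeed, its exterior square $L$-function is the product of $\zeta(s)$ and the $L$-functions of $\Sym^4f,\Sym^8f,\dots,\Sym^{2n-2}f$, so it has a pole at $s=1$. The Zariski closure of the image of $\rho_f$ contains $\SL_2$ \cite{Rib}, so $V_\pi$ is absolutely irreducible over every number field. The Hodge--Tate weights are $\tfrac12(-1\pm j(k-1))$ for odd $j$ with $1\le j\le n$, and these differ from $0$ and $-1$.

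\part{Symmetric powers modulo two}

\section{A self-dual lattice}

\subsection{Setup}
Let $n$ be odd, and let $x,y$ be the standard basis of $\cO^2$. The space $\Sym^n(E^2)$ has an alternating form on which $\GL_2$ acts through $\det^n$. It pairs $x^ay^{n-a}$ with $x^{n-a}y^a$ to give $(-1)^a\binom na^{-1}$, and all other pairs of monomials to zero. Enlarging $E$, put
\[
 e_a=\tbinom na^{1/2}x^ay^{n-a}\qquad(0\le a\le n),
\]
using the same square root for $a$ and for $n-a$. The lattice $\Lambda=\bigoplus_a\cO e_a$ is self-dual.

\begin{lemma}\label{lem:lattice}
The action of $\GL_2$ in the basis $(e_a)$ is given by polynomials with coefficients in $\cO$. In particular, $\GL_2(\cO)$ preserves $\Lambda$, and it acts on $\Lambda/2\Lambda$ through $\GL_2(\cO/2)$.
\end{lemma}

\begin{proof}
Diagonal matrices in $\GL_2(\cO)$ preserve $\Lambda$, as does the exchange of $x$ and $y$. Under the substitution $x\mapsto x+ty$, the coefficient of $e_b$ in the image of $e_a$, for $b\le a$, is
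\[
 \pm\left(\tbinom ab\tbinom{n-b}{a-b}\right)^{1/2}t^{a-b}.
\]
These elements generate $\GL_2(\cO)$, and the same argument applies over every finite extension of $E$. So the polynomials take integral values on $\GL_2(\overline\ZZ_2)$. Since $\GL_2(\overline\FF_2)$ is Zariski dense in the space of matrices, their coefficients are integral.
\end{proof}

For $f$ as in Section \ref{sect:sym}, let $T_{f,n}$ be the lattice $\Lambda$ with the action $\Sym^n\rho_f\otimes\eps^{(1-n)/2}$. It satisfies the conditions imposed on $T$ at the start of Section \ref{sect:notations}. By the lemma, it does not depend on the choice of basis of $\cO^2$. As $\eps\equiv1\bmod2$, the group $\Gamma$ is a quotient of the image of $\rho_f$ in $\SL_2(\cO/2)$.

\subsection{Switching primes}

\begin{definition}
Let $j\ge3$ be odd. We say $f$ is \emph{dihedral of order $j$} at an odd prime $\ell$ if $\rho_f|_{G_{\QQ_\ell}}$ is absolutely irreducible and $\rho_f(I_\ell)$ is cyclic of order $j$.
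\end{definition}

In this case there is a basis of $\cO^2$ in which $I_\ell$ acts by $\theta\oplus\theta^{-1}$, with $\theta$ of order $j$. By irreducibility, $\Frob_\ell$ exchanges the two eigenlines. So the next lemma applies.

\begin{lemma}\label{lem:switch}
Let $\ell$ be an odd prime. Suppose that, in some basis of $\cO^2$, the group $I_\ell$ acts by $\theta\oplus\theta^{-1}$ with $\theta$ of odd order $j\ge1$, and $\rho_f(\Frob_\ell)$ is antidiagonal modulo $2$. Then $\ell$ is a switching prime for $T_{f,n}$.
\end{lemma}

\begin{proof}
The inertial invariants have as a basis the $e_a$ with $j\mid 2a-n$. An antidiagonal element of $\SL_2(\cO/2)$ has square $1$, and it exchanges the lines spanned by $e_a$ and $e_{n-a}$. Since $n$ is odd, these lines are distinct.
\end{proof}

\section{Forms with large residual image}\label{sect:large}

In this section and the next, $n\equiv3\bmod4$, and $J$ is the set of positive integers $j\le n$ with $j\equiv n\bmod8$.

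\begin{proposition}\label{prop:large}
Suppose that the image of $\bar\rho_f$ is conjugate to $\SL_2(\FF_q)$ with $q>n$, and that for each $j\in J$ the form $f$ is dihedral of order $j$ at some prime $\ell_j$. Then $T=T_{f,n}$ is admissible, and $\beta(T)\le n^2/q$.
\end{proposition}

\begin{proof}
We may assume that the image is $G=\SL_2(\FF_q)$. Let $L(j)$ be the simple module of highest weight $j$ for the algebraic group $\SL_2$ in characteristic $2$. By Steinberg's theorems \cite{Ste}, it is a tensor product of Frobenius twists of the standard module, one for each non-zero binary digit of $j$. For $j<q$, these modules restrict to distinct, absolutely irreducible, self-dual representations of $G$.

Write $n=4a+3$. The character of $\Sym^n$ is the product of the character of $L(3)$ and the second Frobenius twist of the character of $\Sym^a$. The composition factors of $\Sym^a$ have the form $L(b)$ with $b\le a$ and $b\equiv a\bmod2$. So those of $\Tb$ are $L(j_1),\dots,L(j_s)$ with $j_i\in J$. Each occurs once, because the weights of $\Sym^n$ have multiplicity one. We order them so that $j_1<\dots<j_s$.

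If a simple submodule $M\subseteq\Tb$ were isotropic, it would occur both in $M^\perp$ and as the quotient $\Tb/M^\perp\cong M^\vee\cong M$. This is impossible, so $M$ is an orthogonal direct summand. By induction, $\Tb$ is the orthogonal direct sum of modules $M_i\cong L(j_i)$. We now check the conditions of Definition \ref{def:adm}.

(a) Each $M_i$ is a tensor product of at least two twists of the standard module. By Alperin \cite{Alp}, the only simple $G$-modules in characteristic $2$ with non-zero $H^1$ are the two-dimensional ones. So $H^1(G,M_i)=0$.

Let $\Gamma'$ be the image of $\rho_f$ in $\SL_2(\cO/2)$, and $P$ the kernel of $\Gamma'\to G$. The graded pieces of the congruence filtration on $P$ embed in the space of $2\times2$ matrices over $\FF$, on which $G$ acts by conjugation. After applying $-\otimes_{\FF_2}\overline\FF_2$, the composition factors of this space have dimension at most $2$, whereas those of $M_i$ have dimension at least $4$. So there is no non-zero equivariant homomorphism $P\to M_i$. Inflation--restriction gives $H^1(\Gamma',M_i)=0$, and hence $H^1(\Gamma,M_i)=0$.

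(b) Take $\lambda_i=\ell_{j_i}$, which is a switching prime by Lemma \ref{lem:switch}. The weights of $L(j_h)$ are odd integers in $[-j_h,j_h]$, and $\pm j_h$ occur once each. The invariants of an element of order $j_i$ are spanned by the vectors whose weight is divisible by $j_i$. They have dimension $0$ for $h<i$, and dimension $2$ for $h=i$.

(c) An element of $G$ of order $q+1>n$ fixes no non-zero vector of $\Tb$. Since $q\ge4$, the group $G$ is perfect, so the field cut out by $\bar\rho_f$ is linearly disjoint from any given quadratic field. The Chebotarev theorem then gives a neutral prime which is inert in that field.

Finally, an element of $G$ with a non-zero fixed vector has an eigenvalue $\zeta$ satisfying $\zeta^j=1$ for some odd positive $j\le n$. This leaves at most $(n+1)(n+3)/8$ possible traces. Each trace is attained by at most $q(q+1)$ elements of $G$. So
\[
 \beta(T)\le\frac{(n+1)(n+3)}{8(q-1)}\le\frac{n^2}{q}.\qedhere
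\]
\end{proof}

\begin{theorem}\label{thm:large}
Let $f$ be a newform of even weight $k\ge4$, odd level and trivial character, satisfying the hypotheses of Proposition \ref{prop:large}. Then there is $\beta<1$, with $\beta\le n^2/q$, such that
\[
 N^\pm(\Sym^nf,X)\gg X/(\log X)^\beta.
\]
\end{theorem}

\begin{proof}
The residual image is not solvable, so $f$ is not CM. By Section \ref{sect:sym} and Proposition \ref{prop:large}, we may apply Theorem \ref{thm:general}.
\end{proof}

\begin{remark}
For $n\equiv1\bmod4$, the standard module is a constituent of $\Tb$. It has non-zero $H^1$ when $q\ge4$, so condition (a) fails. In Section \ref{sect:CM} we reach these values of $n$ using forms with dihedral residual image.
\end{remark}

\section{Variation in the weight}\label{sect:weight}

\subsection{Setup}
Fix an odd integer $r>n+1$. For $j\in J\cup\{r\}$, choose distinct odd primes $\ell_j\equiv-1\bmod j$, with $\ell_r\equiv1\bmod8$. Put $N=\prod_j\ell_j^2$. For even $k\ge4$, let $\cH_k$ be the set of newforms of weight $k$, level $N$ and trivial character which are dihedral of order $j$ at $\ell_j$ for every $j\in J\cup\{r\}$.

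\begin{proposition}\label{prop:family}
We have $\#\cH_k\gg k$ for large even $k$. Every $f\in\cH_k$ satisfies the hypotheses of Proposition \ref{prop:large}, with $q\ge r-1$.
\end{proposition}

\begin{proof}
A character of $\FF_{\ell_j^2}^\times$ of order $j$ defines a supercuspidal inertial type of conductor $\ell_j^2$ and trivial determinant. By \cite[Theorem 1.1]{Wei}, the number of newforms of weight $k$ with these inertial types, and unramified elsewhere, grows linearly in $k$. They all lie in $\cH_k$.

Let $f\in\cH_k$. The restriction of $\bar\rho_f$ to the decomposition group at $\ell_r$ is absolutely irreducible. By Dickson's classification, the image of $\bar\rho_f$ is therefore dihedral or conjugate to some $\SL_2(\FF_q)$. In the dihedral case, $\bar\rho_f$ is induced from a quadratic field. This field is unramified at all odd primes, because inertia there has image of odd order, so it lies in $\QQ(\mu_8)$. Then $\ell_r$ splits in it, which contradicts the local irreducibility.

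So the image is $\SL_2(\FF_q)$. It contains an element of order $r$, whence $q+1\ge r$.
\end{proof}

In particular, the exponent $\beta$ in Theorem \ref{thm:large} can be made arbitrarily small by taking $r$ large.

\subsection{A uniform bound}
The next lemma uses the familiar principle that congruences between different weights can be seen by trivialising the coefficients in group cohomology.

\begin{lemma}\label{lem:finite}
As $f$ runs over $\bigcup_k\cH_k$, the representations $\rho_f\bmod2\cO$ cut out only finitely many number fields.
\end{lemma}

\begin{proof}
Let $\Delta=\Gamma_1(N)\cap\Gamma(2)$ and $L_k=\Sym^{k-2}\ZZ^2$. Let $\mathbf T$ be the polynomial ring over $\ZZ$ in the Hecke operators $T_\ell$ for $\ell\nmid2N$. These act through the double cosets of $\operatorname{diag}(1,\ell)$, all of whose elements are congruent to the identity modulo $2$. So there is a $\mathbf T$-equivariant injection
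\[
 H^1(\Delta,L_k)/2\hookrightarrow H^1(\Delta,L_k/2)\cong H^1(\Delta,\FF_2)^{\oplus(k-1)}.
\]
Let $\mathfrak a$ be the annihilator of $H^1(\Delta,\FF_2)$, which has finite index in $\mathbf T$. If $t\in\mathfrak a$, then $t/2$ preserves $H^1(\Delta,L_k)$ modulo torsion, so its eigenvalues are algebraic integers. By the Eichler--Shimura isomorphism, the kernel $\mathfrak a_f$ of the homomorphism $\mathbf T\to\cO/2$ attached to $f$ contains $\mathfrak a$. There are thus finitely many possibilities for $\mathfrak a_f$.

The function $\tr\rho_f\bmod2$ takes values in the subring $\mathbf T/\mathfrak a_f$ of $\cO/2$, and it sends $\Frob_\ell$ to $T_\ell$. So it is determined by $\mathfrak a_f$. Since $\bar\rho_f$ is absolutely irreducible, the image of $\rho_f$ spans the matrix algebra over $\cO$. Hence $\rho_f(g)\equiv1\bmod2$ if and only if $\tr\rho_f(gh)\equiv\tr\rho_f(h)\bmod2$ for all $h$. So $\mathfrak a_f$ determines the kernel of $\rho_f\bmod2$.
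\end{proof}

\begin{theorem}\label{thm:uniform}
There is a constant $D$, independent of $k$, such that every $f\in\cH_k$ satisfies
\[
 L(\Sym^nf\otimes\chi_d,\tfrac12)\ne0
\]
for some square-free $d$ with $0<d\le D$.
\end{theorem}

\begin{proof}
For the lattices $T_{f,n}$, we may take $S$ to consist of $\infty$ and the primes dividing $2N$. By Lemmas \ref{lem:lattice} and \ref{lem:finite}, only finitely many fields $F$ occur. Now apply the last assertion of Theorem \ref{thm:general}.
\end{proof}

\begin{remark}
Since $n$ is odd, we have $\Sym^nf\otimes\chi_d=\Sym^n(f\otimes\chi_d)$. It follows that, in every large even weight $k$, there are $\gg k$ newforms $g$ of level dividing $N(D!)^2$ with $L(\Sym^ng,\tfrac12)\ne0$.
\end{remark}

\section{Deformation of CM forms}\label{sect:CM}

\subsection{Setup}
Now let $n$ be any odd positive integer, and let $K_0=\QQ(\sqrt{-11})$. This field has class number one and units $\pm1$, and $2$ is inert in it. For each odd $j$ with $1\le j\le n+2$, choose an odd prime $\ell_j\equiv-1\bmod11j$, all of them distinct. They are inert in $K_0$.

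The ring class group of conductor $\prod_j\ell_j$ is $\prod_j\FF_{\ell_j^2}^\times/\FF_{\ell_j}^\times$. So there is a ring class character $\xi$ of odd order whose restriction to inertia at $\ell_j$ has order $j$, for every $j$. Let $\psi_0$ be the Hecke character of an elliptic curve of conductor $121$ with CM by $K_0$. Let $g$ be the weight $2$ newform attached to $\psi_0\xi$. It has trivial character, its level is prime to $2\ell_1$, and $a_2(g)=0$.

We have $\rho_g=\Ind_{K_0}^{\QQ}\psi$, where the character $\psi$ takes values in an unramified extension of $\QQ_2$. So its reduction $\bar\psi$ modulo $2$ has odd order, and the image of $\rho_g$ modulo $2$ is a dihedral group of twice this order.

\begin{lemma}\label{lem:coleman}
There are infinitely many non-CM newforms $f$ of even weight $k\ge4$, trivial character and level dividing that of $g$, such that $\rho_f\equiv\rho_g\bmod4$ in suitable bases.
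\end{lemma}

\begin{proof}
A $2$-stabilisation of $g$ defines a point of slope $\tfrac12$ on the $2$-adic eigencurve \cite{Buz}. On a small enough affinoid neighbourhood of this point, the slope and the tame character are constant, and the Galois pseudocharacter is constant modulo $4$. The image of this neighbourhood in weight space contains all integers $k$ which are sufficiently close to $2$ in $\ZZ_2$.

For such $k\ge4$, the points of weight $k$ are classical \cite{Kas}. They are cuspidal, because $\bar\rho_g$ is absolutely irreducible. They have finite slope and trivial character, and their slope differs from $(k-2)/2$, so they come from newforms $f$ of odd level. These are not CM, since a CM newform of odd level has slopes $0$, $(k-1)/2$ or $k-1$ at $2$.

If $k\equiv2\bmod4$, our normalisation of $\rho_f$ does not affect it modulo $4$. The congruence of traces then gives a congruence of representations, by Carayol's theorem \cite{Cy}.
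\end{proof}

\subsection{Non-vanishing in every even degree}

\begin{theorem}\label{thm:CM}
For every $f$ as in Lemma \ref{lem:coleman}, the lattice $T_{f,n}$ is admissible. Consequently, for some $\beta<1$,
\[
 N^\pm(\Sym^nf,X)\gg X/(\log X)^\beta.
\]
\end{theorem}

\begin{proof}
Work in the basis in which $\rho_g|_{G_{K_0}}$ is diagonal. Then $\Tb$ is the orthogonal direct sum, over odd $j$ with $1\le j\le n$, of the modules
\[
 M(j)=\FF e_{(n+j)/2}\oplus\FF e_{(n-j)/2}\cong\Ind_{K_0}^{\QQ}\bar\psi^{\,j}.
\]
We order them by increasing $j$. The order of $\bar\psi$ is odd and divisible by $n+2$. So $\bar\psi^{\,j}\ne\bar\psi^{-j}$, and each $M(j)$ is absolutely irreducible.

(a) The group $\Gamma$ has a normal subgroup of odd order, the image of $G_{K_0}$, which has no non-zero invariants on $M(j)$. Hence $H^1(\Gamma,M(j))=0$.

(b) Let $3\le j\le n$. The restriction of $\rho_f$ to $G_{\QQ_{\ell_j}}$ is absolutely irreducible, since its reduction is. By Grothendieck's monodromy theorem, $\rho_f(I_{\ell_j})$ is finite. The kernel of $\GL_2(\cO)\to\GL_2(\cO/4)$ is torsion-free, so this group is cyclic of order $j$, as it is for $g$. Thus $f$ is dihedral of order $j$ at $\ell_j$. At $\ell_1$, the representation $\rho_f$ is unramified, and Frobenius is antidiagonal modulo $2$.

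By Lemma \ref{lem:switch}, $\ell_j$ is therefore a switching prime for every odd $j\le n$. Its inertia group acts trivially on $M(j)$, and it has no non-zero invariants on $M(h)$ for $h<j$.

(c) The prime $\ell_{n+2}$ is neutral, since its inertia group has no non-zero invariants on $\Tb$, and it is inert in $K_0$. Every other quadratic field is linearly disjoint from the dihedral field cut out by $\bar\rho_g$. So it has an inert prime outside $S$ whose Frobenius has order $n+2$ under $\bar\rho_g$, and such a prime is neutral.

Thus $T_{f,n}$ is admissible, and the lower bound follows from Section \ref{sect:sym} and Theorem \ref{thm:general}.
\end{proof}

\end{document}
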